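\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{\textbf{Theorem}}[section]
\newtheorem{lemma}{\textbf{Lemma}}[section]
\newtheorem{proposition}{\textbf{Proposition}}[section]
\newtheorem{corollary}{\textbf{Corollary}}[section]
\newtheorem{remark}{\textbf{Remark}}[section]
\newtheorem{definition}{\textbf{Definition}}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\E{\mathcal{E}}
\def\M{\mathcal{M}}
\def\W{\mathcal{W}}
\def\A{\mathcal{A}}
\def\Res{\mathcal{R}}
\def\bk{\mathbf{k}}
\def\bc{\mathbf{c}}
\def\D{\mathsf{D}}
\def\B{\mathsf{B}}
\def\dd{\mathsf{d}}
\def\nn{\mathfrak{n}}
\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{Dislocation dynamics and the Peach--Koehler law\\ for the modified phase-field crystal equation}
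\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the phase-field crystal (PFC) equation and its modification with an inertial term in two dimensions. These equations contain no reference lattice, no slip planes and no rule for the motion of defects, and they are expected to generate dislocation dynamics by themselves. We prove that they do, at small undercooling $\epsilon$ and for mean densities in an interval adjacent to the melting line. The domain is periodic, of size $\epsilon^{-1/2}\ll L\le\epsilon^{-\alpha}$ with $\alpha<1$, and the initial data are well prepared. We show that any finite number of edge dislocations of the hexagonal crystal persist up to their first collision, that no other defect is created, and that the trajectories converge to solutions of the Peach--Koehler law. The mobility is explicit. It is inversely proportional to $\log(\epsilon^{1/2}L)$, it does not depend on the relaxation time, and it is exactly $9/5$ times as large for glide as for climb. A central step is the existence and compactness of energy minimizing dislocation cores for the degenerate amplitude equations.

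\medskip\noindent
\textbf{MSC 2020:} 35B36, 35B25, 35Q56, 74E15, 74N05.
\end{abstract}

\section{Introduction}
\noindent
The phase-field crystal (PFC) model of Elder et al. \cite{EKHG,EG} describes a solid by an atomic density $\phi$ with free energy
\[
E(\phi)=\int_Q\Big(\frac12|(1+\Delta)\phi|^2-\frac\epsilon2\phi^2+\frac14\phi^4\Big)dy,
\]
where $Q$ is a periodic domain and $\epsilon$ measures the undercooling. The density evolves by
\be
\beta\phi_{tt}+\phi_t=\Delta\big[(1+\Delta)^2\phi-\epsilon\phi+\phi^3\big].\label{mpfc}
\ee
The case $\beta=0$ is the PFC equation, and $\beta>0$ gives the modified (MPFC) equation of Stefanovic et al. \cite{SHP}. Equation \eqref{mpfc} is invariant under all translations and rotations. Its purpose is to obtain the lattice, its elasticity and its plasticity from a single scalar equation. In particular, dislocations should appear as structures of the solution, and they should move in response to the force of Peach and Koehler \cite{PK}.

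There is much numerical and formal evidence for this picture. Glide and climb were simulated in \cite{BGE}. An overdamped Peach--Koehler law with isotropic mobility was derived formally in \cite{SAV}, from the amplitude expansion and an ansatz for the core (see also the review \cite{SE}). In pattern formation the same objects are called penta-hepta defects. Their structure, and a logarithmically divergent mobility tensor, were studied formally in \cite{PN,Ts}.

The rigorous theory of \eqref{mpfc} has so far addressed other questions. Global solutions were constructed in \cite{WW}. Grasselli and Wu \cite{GW,GW2} proved well-posedness in the energy space, the existence of exponential attractors, and the convergence of each trajectory to an equilibrium. Their results concern a fixed domain and do not describe what a trajectory does before it settles. Steady states on fixed domains were validated by computer in \cite{MCL}, and dislocations of stripes were constructed for an anisotropic Swift--Hohenberg equation in \cite{HS}. Laws of motion are known for Ginzburg--Landau vortices \cite{Lin,JS,SS}, and for dislocation models in which a slip plane or a reference lattice is prescribed (e.g., \cite{GM,ADGP}). We are not aware of any rigorous derivation of dislocation motion from \eqref{mpfc}, or from its amplitude equations.

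The aim of this paper is to give such a derivation in two dimensions. Let $\bar\phi$ be the mean density. As $\epsilon\to0$, the hexagonal crystal melts at $\bar\phi^2/\epsilon=15/37$. We fix this ratio in a suitable open interval with right endpoint $15/37$, and we denote by $\sigma\sim\epsilon^{1/2}$ the amplitude of the crystal. A dislocation core has size $1/\sigma$. We take domains of size $L$, where $\epsilon^{-1/2}\ll L\le\epsilon^{-\alpha}$ and $\alpha<1$, and data with finitely many dislocations and asymptotically minimal energy. Our main result, Theorem \ref{main}, follows the solution of \eqref{mpfc} for times of order $L^2\log(\sigma L)$. It shows that the limiting trajectories obey the law which, in the original units, reads
\be
\text{velocity}=\frac{1}{8\pi\sigma^2\log(\sigma L)}\Big(\frac95\,F_{\rm glide}+F_{\rm climb}\Big).\label{phys}
\ee
Here $F_{\rm glide}$ and $F_{\rm climb}$ are the parts of the Peach--Koehler force parallel and orthogonal to the Burgers vector, in an isotropic solid whose two Lam\'e moduli equal $3\sigma^2$. The law holds for every fixed $\beta\ge0$. The mobility differs from the isotropic one of \cite{SAV} because, in our limit, the drag comes from the far field of a dislocation and not from its core.

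There are two main obstacles. First, the usual justification of amplitude equations \cite{CE,Sch} covers times of order $\epsilon^{-1}$, during which a dislocation barely moves. We do not compare $\phi$ with an exact solution of the amplitude equations. We show instead that the spectrum of $\phi$ stays clustered at the reciprocal lattice (in the sense of Eckhaus \cite{Eck}) for as long as its amplitudes stay regular.

Second, the amplitude equations for hexagons are degenerate: each amplitude diffuses in one direction only. They have stationary solutions with arbitrarily large gradient, namely rotated crystals. One must therefore exclude that a small, strongly rotated grain develops inside a core. We do so by compensated compactness, in its bilinear and trilinear forms \cite{Ta,JMR}. The key observation is that, near melting, it is cheaper to replace such a grain by liquid. Once this is known, we can adapt the energy method for Ginzburg--Landau vortices \cite{BBH,Lin,JS,SS}. Regularity, the law of motion and the asymptotic minimality of the energy are then propagated together.

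The paper is organized as follows. Section 2 introduces the scaling, the amplitudes and the limiting elastic problem. Section 3 contains a priori estimates that are uniform in time (cf. Proposition \ref{cluster}). Minimizing cores are studied in Section 4 (Theorem \ref{core}), and the energy of a system of dislocations is expanded in Section 5 (Theorem \ref{expansion}). Section 6 is devoted to the law of motion (Theorem \ref{main}).

Several questions remain open. We do not compute the width of the admissible interval of densities, we do not continue the motion through collisions, and we do not treat relaxation times so large that dislocations acquire a mass. The condition $\alpha<1$ is probably technical. Some upper bound on $L$ should be necessary, however, since the lattice is expected to pin defects when the forces are very small (cf. \cite{BV,BGE}).

\section{Preliminaries}
\textit{Notation.} Fix unit vectors $k_1,k_2,k_3\in\R^2$ with $k_1+k_2+k_3=0$. We write
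\[
\partial_j=k_j\cdot\nabla,\qquad \nabla_Y=Y\cdot\nabla,\qquad \bk Y=(k_j\cdot Y)_{j=1,2,3},\qquad Y^\perp=(-Y_2,Y_1).
\]
The hexagonal lattice is $\Lambda=\{b:\ \bk b\in2\pi\mathbb{Z}^3\}$, and $\Lambda^*=\mathbb{Z}k_1+\mathbb{Z}k_2$. The six shortest vectors of $\Lambda$ have length $4\pi/\sqrt3$. For these, $\bk b/2\pi$ is a permutation of $(1,-1,0)$. Products and exponentials in $\mathbb{C}^3$ are taken componentwise. The norm and the real scalar product of $L^2$ are $\|\cdot\|$ and $(\cdot,\cdot)$. We set $D_\rho=B_{2\rho}\setminus B_\rho$, we fix a radial mollifier $\eta$ supported in $B_1$, and we put $\eta_h=h^{-2}\eta(\cdot/h)$.

\medskip
\textit{Scaling.} Fix $\beta\ge0$ and $r\in(0,15/2)$. For $\sigma>0$ let
\be
\kappa=r+15,\qquad d=\frac{15}2-r,\qquad \epsilon=\Big(\frac{\kappa^2}{12}-r\Big)\sigma^2,\qquad \bar\phi=-\frac{\kappa\sigma}6.\label{param}
\ee
As $r$ runs through $(0,15/2)$, the ratio $\bar\phi^2/\epsilon$ increases from $1/3$ to $15/37$. The sign of $\bar\phi$ is immaterial. With $\phi=\bar\phi+\sigma u$, equation \eqref{mpfc} becomes
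\be
\beta u_{tt}+u_t=\Delta\big[(1+\Delta)^2u+\sigma^2f(u)\big],\qquad f(u)=ru-\frac\kappa2u^2+u^3.\label{equ}
\ee
Fix a sublattice $\Gamma\subset\Lambda$ of rank two and $\alpha\in(\frac12,1)$. The domain is $Q=\R^2/L\Gamma$, with $L\in\mathbb{N}$. We consider a sequence of pairs $(\sigma,L)$, whose index is omitted, such that
\be
R:=\frac{\sigma L}2\to\infty,\qquad L\le\epsilon^{-\alpha}.\label{window}
\ee
Thus $\sigma\to0$ and $\sigma R\log L\to0$. The slow variables are
\[
x=\frac{\sigma y}2\in\T_R:=\R^2/R\Gamma,\qquad T=\sigma^2t,\qquad \tau=\frac{T}{R^2\ell},\qquad\text{where }\ell=\log R.
\]
We also fix an integer $m\ge11$ so large that
\be
(2\alpha-1)\Big(1+\frac2{m-1}\Big)<1.\label{m}
\ee
For $\beta>0$, equation \eqref{mpfc} is globally well posed by \cite[Theorem 4.1]{GW}, whose proof applies to any flat torus. The parabolic case $\beta=0$ is classical. We only use smooth data, and then the solutions are smooth.

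\medskip
\textit{Amplitudes.} To $A:\T_R\to\mathbb{C}^3$ we associate
\[
u[A](y)=2\Re\sum_jA_j(\sigma y/2)e^{ik_j\cdot y}.
\]
Conversely, let $\chi_0$ be smooth, equal to $1$ on $B_{1/8}$ and supported in $B_{1/4}$. The \emph{amplitudes} $A=\Pi u$ of a function $u$ on $Q$ are given by $A_j(\sigma y/2)=\chi_0(-i\nabla_y)(e^{-ik_j\cdot y}u)$. Their energy is
\[
\E(A;\Omega)=\int_\Omega\mathsf{e}(A)\,dx,\qquad \mathsf{e}(A)=\sum_j|\partial_jA_j|^2+V(A),
\]
\[
V(A)=r|A|^2-2\kappa\Re(A_1A_2A_3)+\frac32\sum_j|A_j|^4+6\sum_{j<l}|A_j|^2|A_l|^2+d.
\]
We write $\E(A)=\E(A;\T_R)$ and $V'_j=\partial V/\partial\bar A_j$. Then $\E'(A)Z=-2(g(A),Z)$, where
\[
g_j(A)=\partial_j^2A_j-V'_j(A),\qquad V'_1(A)=(r+3|A_1|^2+6|A_2|^2+6|A_3|^2)A_1-\kappa\bar A_2\bar A_3.
\]
The density $\mathsf{e}(A)$ is invariant under the phase shifts $A\mapsto e^{i\bk\bc}A$, $\bc\in\R^2$. It is also invariant under the maps $A\mapsto e^{i\omega\bk x^\perp}A$, $\omega\in\R$, which we call \emph{rotations}.

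\medskip
\textit{The potential.} Put $p=|A_1A_2A_3|^{1/3}$. The inequality of arithmetic and geometric means, applied to the quartic terms, gives
\[
V\ge(1-p)^2\Big(\frac{45}2p^2+2dp+d\Big)+2\kappa\big(p^3-\Re(A_1A_2A_3)\big)+r\big(|A|^2-3p^2\big).
\]
The three terms are nonnegative for $0\le r\le15/2$. Let $\M=\{e^{i\bk\bc}:\bc\in\R^2\}$, and let $V_\circ$ be the potential at the melting value $r=15/2$. Expanding near $\M$ and near $0$, and using that $V$ is affine in $r$, we find
\be
V\ge c\dist(A,\M)^2,\qquad V_\circ\ge c\dist(A,\M\cup\{0\})^2,\qquad V\ge\frac{2r}{15}V_\circ.\label{Vlow}
\ee
Moreover, $V=0$ on $\M$.

We need two further properties. The diagonal blocks of the real derivative $H=DV'(A)$ have the form $H_{jj}Z=(r+6|A|^2)Z+3A_j^2\bar Z$. Hence
\be
\Re(\bar ZH_{jj}Z)\ge r|Z|^2\qquad\text{for all }Z\in\mathbb{C}.\label{convex}
\ee
Next, projecting all components onto the closed unit disc does not increase $\mathsf e(A)$, and it strictly decreases $V$ wherever it changes $A$. Indeed, if $|A_1|=M>1$ and $|A_2|,|A_3|\le M$, then
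\[
\tfrac12\partial V/\partial|A_1|\ge rM+3M^3+(12M-\kappa)|A_2A_3|\ge\min\{rM,\ M(15M-r)(M-1)\}>0,
\]
and it suffices to lower the level of truncation continuously to $1$.

\medskip
\textit{Elasticity.} If $A=e^{i\bk U}$, where $U$ has values in $\R^2/\Lambda$, then
\[
\mathsf{e}(A)=|s|^2=\frac38\big((\operatorname{div}U)^2+2|\operatorname{sym}\nabla U|^2\big),\qquad s_j=k_j\cdot\partial_jU.
\]
The stress is $\mathbb{S}=2\sum_js_jk_j\otimes k_j$. The equilibrium equation $\operatorname{div}\mathbb{S}=0$ means that $\partial_js_j$ does not depend on $j$. The Volterra dislocation with Burgers vector $b\in\Lambda$ is (see \cite{HL})
\[
U_b(x)=\frac1{2\pi}\Big[\Big(\theta+\frac13\sin2\theta\Big)b-\frac13\big(\log|x|+\cos2\theta\big)b^\perp\Big],
\]
where $\theta$ is the angle from $b$ to $x$. In the orthonormal frame along $b$ and $b^\perp$,
\[
\nabla U_b=\frac{|b|}{6\pi|x|}\begin{pmatrix}-2\sin\theta-\sin3\theta&4\cos\theta+\cos3\theta\\-2\cos\theta+\cos3\theta&\sin3\theta\end{pmatrix}.
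\]
From this formula one checks that $\operatorname{div}\mathbb{S}=0$ in $\mathcal{D}'(\R^2)$, and that
\be
\int_{B_\rho\setminus B_1}|s|^2=K_b\log\rho,\qquad 2\int_{B_\rho\setminus B_1}|\bk\nabla_YU_b|^2=(\B_bY\cdot Y)\log\rho,\label{KB}
\ee
where
\be
K_b=\frac{|b|^2}{4\pi},\qquad \B_b=\frac3{2\pi}\Big(\frac59\,b\otimes b+b^\perp\otimes b^\perp\Big).\label{drag}
\ee
For a shortest vector we have $K_b=K:=4\pi/3$.

Fix shortest vectors $b_1,\dots,b_N$ with sum zero, and let $a=(a_1,\dots,a_N)$ be distinct points of $\T_1$. Consider the smooth maps $U:\T_1\setminus\{a_i\}\to\R^2/\Lambda$ such that $U-U_{b_i}(\cdot-a_i)$ is smooth near $a_i$ for each $i$. Their homotopy classes correspond to the possible mean distortions. We fix one class and carry it along when $a$ moves, so that $a$ ranges in the universal cover of the configuration space. By Korn's inequality, the class contains an equilibrium $U_a$, unique up to a constant. Its \emph{renormalized energy} (cf. \cite{BBH,CL}) is the smooth function
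\[
W(a)=\lim_{\rho\to0}\Big(\int_{\T_1\setminus\bigcup_iB_\rho(a_i)}|s|^2-NK\log\frac1\rho\Big).
\]
If $\chi$ is smooth, equal to $1$ near $a_i$ and to $0$ near the other points, then
\be
\nabla_{a_i}W\cdot Y=\int_{\T_1}\Big(|s|^2\nabla_Y\chi-2\sum_js_j\,(k_j\cdot\nabla_YU_a)\,\partial_j\chi\Big).\label{eshelby}
\ee
To see this, transport $U_a$ by $\mathrm{id}+h\chi Y$. The right-hand side is the derivative at $h=0$ of the renormalized energy of the transported field. That field differs from the equilibrium with the same singularities by a smooth function of size $O(h)$, so the two energies differ by $O(h^2)$.

The integral in \eqref{eshelby} is Eshelby's form of the \emph{Peach--Koehler force}. Its classical evaluation, which we shall not need, is $-\nabla_{a_i}W=-(\mathbb{S}_ib_i)^\perp$, where $\mathbb{S}_i$ is the stress of $U_a-U_{b_i}(\cdot-a_i)$ at $a_i$.

\medskip
\textit{Phase variables.} Let $A^*=e^{i\bk U}$, where $U=U_b$ on $\R^2$, or $U=U_a(\cdot/R)$ on $\T_R$. Let $s$ be the strain of $U$, and let $\dd$ be the distance to its singular points. Then $|\nabla^pU|\le C_p\dd^{-p}$ for $p\ge1$, locally uniformly in $a$. Wherever $A=A^*e^w$, we write
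\[
w=\psi+i\vartheta,\qquad\varphi=\sum_j\vartheta_j,\qquad z=\big(\psi,\varphi,(\partial_j\psi_j)_j,(\partial_j\vartheta_j)_j\big),\qquad\Sigma=(0,0,0,s).
\]
Since $V(A)$ depends only on $(\psi,\varphi)$, we have
\[
\mathsf{e}(A)=\W(\Sigma+z),\qquad\W(\psi,\varphi,p,q)=\sum_je^{2\psi_j}(p_j^2+q_j^2)+V.
\]
By \eqref{Vlow}, $\W$ is uniformly convex on a ball around $0$. Moreover $\W(\Sigma)=|s|^2$. The equilibrium equation gives $\sum_j\vartheta_j\partial_js_j=\varphi\,\partial_1s_1$, and therefore
\be
\nabla\W(\Sigma)\cdot z=2\sum_j\big(s_j\partial_j\vartheta_j+s_j^2\psi_j\big)=2\sum_j\partial_j(s_j\vartheta_j)+O(\dd^{-2}|z|).\label{linear}
\ee
Around a singular point we set
\[
\nn_\rho=\|z\|_{L^2(D_\rho)}+\rho^{-1}\min_{\bc\in\R^2}\|\vartheta-\bk\bc\|_{L^2(D_\rho)}.
\]
On $\T_R$, the symbol $\nn_\rho$ denotes the sum over the singular points. We claim that
\be
\Big|\sum_j\int_{\partial B_\rho}s_j\vartheta_j\,k_j\cdot\nu\Big|\le C\nn_\rho.\label{flux}
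\ee
Indeed, the total traction on $\partial B_\rho$ vanishes, so we may subtract $\bk\bc$ from $\vartheta$. We then apply the divergence theorem on $D_\rho$ with a cutoff function.

The energy does not control $\nabla\vartheta$, but we have the following substitute for Korn's inequality. Put $\mathbb{D}\vartheta=((\partial_j\vartheta_j)_j,\varphi)$.

\begin{lemma}\label{korn}
Let $\vartheta$ be defined on $\R^2$ or on $\T_R$, with $\mathbb{D}\vartheta\in L^2$. Then
\[
\vartheta=\omega\bk x^\perp+\vartheta'+\vartheta'',\qquad\|\nabla\vartheta'\|+\|\vartheta''\|\le C\|\mathbb{D}\vartheta\|,
\]
for some $\omega\in\R$, with $\omega=0$ on $\T_R$. For a smooth $w$ on $\T_R$ we also have
\be
\min_\bc\|w-i\bk\bc\|\le CR\|z\|,\qquad\|\nabla w\|^2\le C\|z\|\big(\|z\|+\|\nabla^2w\|\big).\label{korn2}
\ee
\end{lemma}
\begin{proof}
For every $q\in\R^2$, at least two of the numbers $|k_j\cdot q|$ are not less than $|q|/2$. Hence the symbol of $\mathbb{D}$ is bounded below by $c\min(|q|,1)$. Splitting the frequencies at $|q|=1$ proves all assertions on $\T_R$.

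On $\R^2$, every second derivative of $\vartheta$ is a combination of derivatives of $\mathbb{D}\vartheta$. For instance, $\partial_1\partial_2\vartheta_3=\partial_1\partial_2\varphi-\partial_2(\partial_1\vartheta_1)-\partial_1(\partial_2\vartheta_2)$. Thus $\vartheta$ is tempered whenever $\mathbb{D}\vartheta$ is. The same splitting gives the decomposition up to a polynomial $P$. The polynomials $\partial_jP_j$ and $\nabla\sum_jP_j$ belong to $H^{-1}(\R^2)$, so they vanish. It follows that $P$ is affine, and then that $P=\omega\bk x^\perp+\mathrm{const}$.
\end{proof}

If $\omega=0$ we write $\vartheta\in\dot H^1+L^2$. In this case Poincar\'e's inequality gives, for $\rho\ge1$,
\be
\nn_\rho^2\le C\int_{D_\rho}\big(|z|^2+|\nabla\vartheta'|^2+|\vartheta''|^2\big).\label{nsum}
\ee

\textit{Notion of dislocation.} For $\xi=Ra$ let $\Omega_\rho=\T_R\setminus\bigcup_iB_\rho(\xi_i)$. We fix $\delta_0\in(0,\frac14)$ so small that \eqref{small} below places $\Sigma+z$ in the ball where $\W$ is uniformly convex, when $\varphi$ is chosen close to $0$.

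\begin{definition}\label{defcore}
A smooth field $A$ on $\T_R$ has \emph{cores of radius $\rho$ at $\xi$} if, on $\Omega_\rho$, one has $A=A^*e^w$ with a continuous single-valued $w$, and
\be
\dist(A,\M)+|\nabla A|\le\delta_0.\label{small}
\ee
\end{definition}

Thus $u[A]$ is a slightly deformed hexagonal pattern outside $N$ discs, and the Burgers vector of the $i$th disc is $b_i$. To locate the cores, fix a smooth probability density $\varpi$ on $\mathbb{C}$ supported in $B_{1/2}$. Let $j$ be the index with $k_j\cdot b_i=2\pi$. The function $\varpi(A_j)\det\nabla A_j$ vanishes on $\Omega_\rho$ and has integral $1$ over the $i$th disc. The \emph{center} of the $i$th core is
\be
\int_{B_\rho(\xi_i)}x\,\varpi(A_j)\det\nabla A_j\,dx.\label{center}
\ee
Its distance from $\xi_i$ is bounded in terms of $\rho$ and $\|A\|_{C^1}$.

\section{A priori estimates}
\noindent
We begin with a linear estimate which replaces parabolic regularity. It rests on \eqref{convex} and on the fact that different amplitudes diffuse in different directions.

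\begin{lemma}\label{lin}
Let $p\in\{2,\infty\}$, and denote by $|\cdot|_p$ the norm of $L^\infty(0,T_1;L^p)$ on $\R^2$ or $\T_R$. Let $H_{jl}(x,T)$ be bounded real-linear maps of $\mathbb{C}$ which satisfy \eqref{convex} and have a common modulus of continuity in $x$. If $|Z|_p<\infty$ and
\[
\partial_TZ_j-\partial_j^2Z_j+\sum_lH_{jl}Z_l=F_j,\qquad j=1,2,3,
\]
then
\[
|Z|_p\le C\big(|F|_p+|\eta_h*Z|_p+\|Z(0)\|_{L^p}\big).
\]
The constants $C$ and $h>0$ depend only on $r$ and on the bound and the modulus of continuity of $H$. For the stationary system the last term is absent.
\end{lemma}
\begin{proof}
Subtracting $e^{T(\partial_j^2-r)}Z_j(0)$ from $Z_j$, we may assume $Z(0)=0$. Let $\mathcal G_j$ be the inverse of $\partial_T-\partial_j^2+r$ with zero initial data, or the inverse of $r-\partial_j^2$ in the stationary case. Both $\mathcal G_j$ and $\partial_j\mathcal G_j$ are convolutions with finite measures. Hence $|\partial_lZ_l|_p\le C(|Z|_p+|F|_p)$.

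Next, suppose that $(\partial_T-\partial_j^2+H_{jj})Z_j=F'+\partial_jF''$, and put $Z'=\partial_j\mathcal G_jF''$. Kato's inequality and \eqref{convex} give $|Z_j-Z'|\le\mathcal G_j(|F'|+C|Z'|)$. Therefore
\be
|Z_j|_p\le C(|F'|_p+|F''|_p).\label{scalar}
\ee

The difference between the Dirac mass and $\eta_h$ is the divergence of a field of $L^1$ norm $Ch$. For $l\ne j$, we expand this field in the basis $k_j,k_l$ and obtain
\[
Z_l=\eta_h*Z_l+\partial_jY+Y',\qquad|Y|_p\le Ch|Z|_p,\qquad|Y'|_p\le Ch|\partial_lZ_l|_p.
\]
In particular, $|\partial_jY|_p\le C(|Z|_p+|F|_p)$. Given $\delta>0$, choose $\tilde H$ with $|\tilde H-H_{jl}|\le\delta$ and $|\nabla\tilde H|\le C_\delta$, and write
\[
H_{jl}\partial_jY=\partial_j(\tilde HY)-(\partial_j\tilde H)Y+(H_{jl}-\tilde H)\partial_jY.
\]
Then \eqref{scalar} yields
\[
|Z|_p\le C(|F|_p+|\eta_h*Z|_p)+(C\delta+C_\delta h)(|Z|_p+|F|_p).
\]
We conclude by choosing first $\delta$ and then $h$ small.
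\end{proof}

\begin{corollary}\label{smooth}
Let $A$ be a bounded and uniformly continuous solution of $g(A)=0$ on $\R^2$. Then all its derivatives are bounded in terms of $\|A\|_{L^\infty}$ and its modulus of continuity.
\end{corollary}
\begin{proof}
Suppose that $A\in W^{n,\infty}$, $n\ge0$, and let $Z=\nabla^nA(\cdot+Y)-\nabla^nA$. This function solves a stationary system as in Lemma \ref{lin}. For $n=0$ we have $H=\int_0^1DV'(A+\lambda Z)d\lambda$ and $F=0$. For $n\ge1$ we have $H=DV'(A)$ and $F=O(|Y|)$. Since $\eta_h*Z=O(|Y|)$, the lemma gives $A\in W^{n+1,\infty}$.
\end{proof}

We now turn to equation \eqref{equ}. Let $A^0$ be a sequence of fields bounded in $C^p(\T_R)$ for every $p$. We prescribe
\be
u|_{t=0}=u[A^0]-\langle u[A^0]\rangle,\qquad \beta u_t|_{t=0}=0,\label{data}
\ee
where $\langle\cdot\rangle$ is the mean over $Q$. The mean of $u$ then vanishes for all times. We put $A(T)=\Pi u(T/\sigma^2)$. By the smoothness of $A^0$ and \eqref{window}, $A(0)-A^0=O(\sigma^p)$ in $C^p$ for every $p$.

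\begin{proposition}\label{cluster}
Suppose that $\|A(T)\|_{C^m}\le\Theta$ on $[0,T_1]$. If $\sigma$ is small enough, then on this interval
\be
\|u-u[A]\|_{L^\infty}\le\sigma,\qquad\|A\|_{C^{m+1}}\le C,\label{gain}
\ee
and $\partial_TA=g(A)+\Res$, where
\be
\|\Res\|\le C\sigma\|\nabla A\|_{H^2}+C\sigma^2R\log L+CRe^{-T/(\beta\sigma^2)}.\label{res}
\ee
The last term is absent if $\beta=0$. Neither $C$ nor the threshold for $\sigma$ depends on $T_1$.
\end{proposition}
\begin{proof}
\textit{Step 1. Norms.} We give $Q$ the measure $dx=\sigma^2dy/4$, so that $\|1\|\le CR$. Let $e_1,e_2$ be a basis of $\Lambda$. The symbol $\D^p$ denotes any product of $p$ operators chosen among $\partial_{y_1}$, $\partial_{y_2}$ and the lattice differences $u\mapsto\sigma^{-1}(u(\cdot+e_i)-u)$. Let $\|u\|_p$ be the sum of all $\|\D^nu\|$ with $n\le p$. By Plancherel's theorem, this norm is uniformly equivalent to the $L^2$ norm with Fourier weight $\varrho^p$, where
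\[
\varrho(k)=1+|k|+\sigma^{-1}\dist(k,\Lambda^*).
\]
In particular $\|\Pi u\|_{H^p}\le C\|u\|_p$. The sum of $\varrho^{-6}$ over the frequencies of $Q$ is at most $CR^2$, so that $\|u\|_{L^\infty}\le C\|u\|_3$.

Let $u'=u-u[A]$. We work on the maximal subinterval of $[0,T_1]$, starting at $0$, on which
\be
|\D^pu'|\le\sigma\qquad\text{for }p\le m.\label{boot1}
\ee
There we have $|\D^pu|\le C$ for $p\le m$. Let $P$ be the Fourier projection onto $\frac12\le|k|\le\frac32$, and let $P^\perp=I-P$. We show by induction that
\be
\|u\|_p\le CR,\qquad\|P^\perp u\|_p\le C\sigma^2R\log L\qquad\text{for }p\le2m.\label{ind}
\ee
The first bound is clear for $p\le m$. Suppose that $m<p\le2m$ and $\|u\|_{p-1}\le CR$. In the Leibniz formula for $\D^pf(u)$, at most one factor in each term has order greater than $m$. Moreover, a shift by $e_i$ changes $u$ by $O(\sigma)$. Hence
\be
F:=\D^pf(u)=(f'(u)+O(\sigma))\D^pu+O_{L^2}(R).\label{leib}
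\ee
For $p\le m$ we simply have $\|F\|\le CR$.

\smallskip
\textit{Step 2. Noncritical modes.} Suppose that $\beta v_{tt}+v_t+\mathcal Lv=h$ and $\beta v_t(0)=0$, where $\mathcal L\ge\lambda$ is self-adjoint and $0<\lambda\le1$. Testing by $v_t+c\lambda v$, with $c$ small, gives $\mathcal Y'+c'\lambda\mathcal Y\le C\|h\|^2$ for a functional $\mathcal Y$ equivalent to $\beta\|v_t\|^2+(\mathcal Lv,v)$. Thus
\[
\sup_t(\mathcal Lv,v)\le C(\mathcal Lv,v)|_{t=0}+C\lambda^{-1}\sup_t\|h\|^2.
\]
We use this with $\mathcal L=-\Delta(1+\Delta)^2$. On $|k|>\frac32$ we take $v=\Delta^{-1}\D^pu$, $h=\sigma^2F$ and $\lambda=1$. On each of the $O(\log L)$ dyadic shells in $0<|k|<\frac12$ we take $v=\D^pu$, $h=\sigma^2\Delta F$ and $\lambda\sim|k|^2$. The initial terms are smaller than any power of $\sigma$. We obtain
\be
\sup_t\|P^\perp\D^pu\|\le C\sigma^2\log L\,\Big(R+\sup_t\|\D^pu\|\Big).\label{noncrit}
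\ee

\smallskip
\textit{Step 3. Critical modes.} We first prove the G{\aa}rding inequality
\be
\sigma^{-2}\|(1+\Delta)v\|^2+(f'(u)v,v)\ge\frac r2\|v\|^2-C\|\varrho^{-1}v\|^2,\label{garding}
\ee
where $\varrho^{-1}$ acts as a Fourier multiplier. Since $f'(u)\ge r-\kappa u$, we have to estimate $\int uv^2$.

Let $\lambda$ be a large constant. By \eqref{boot1} and the $C^1$ bound on $A$, we can write $u=u^\lambda+O(\lambda^{-1}+\sigma)$, where $u^\lambda$ is bounded and has spectrum within $\lambda\sigma$ of the points $\pm k_j$. Split $v=v'+v''$, where $v'$ carries the frequencies with $||k|-1|\le\lambda\sigma$. Then $\|v''\|\le(\lambda\sigma)^{-1}\|(1+\Delta)v\|$. The unit circles centered at $0$ and at $\pm k_j$ cross transversally at two points of $\Lambda^*$. Hence only frequencies of $v'$ with $\varrho\le C\lambda$ contribute to $\int u^\lambda(v')^2$. It follows that
\[
\Big|\int uv^2\Big|\le C(\lambda^{-1}+\sigma)\|v\|^2+\frac C{\lambda\sigma}\|v\|\,\|(1+\Delta)v\|+C\lambda^2\|\varrho^{-1}v\|^2,
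\]
which gives \eqref{garding}.

Now take $v=P\D^pu$ with $m<p\le2m$, so that $\|\varrho^{-1}v\|\le CR$. On the range of $P$, the scalar product $(v,v')_*=((-\Delta)^{-1}v,v')$ is equivalent to that of $L^2$. Testing the equation for $v$ by $(-\Delta)^{-1}(v+2\beta v_t)$, we get
\[
\frac{d}{dt}\mathcal Y_1+\beta\|v_t\|_*^2+\|(1+\Delta)v\|^2+\sigma^2(F,v)=-2\beta\sigma^2(F,v_t),
\]
where
\[
\mathcal Y_1=\frac12\|v+\beta v_t\|_*^2+\frac{\beta^2}2\|v_t\|_*^2+\beta\|(1+\Delta)v\|^2.
\]
The right-hand side is at most $\frac\beta2\|v_t\|_*^2+C\sigma^4\|F\|^2$. By \eqref{leib} and \eqref{garding},
\[
\frac{d}{dt}\mathcal Y_1+c\sigma^2\mathcal Y_1\le C\sigma^2\big(R^2+\|P^\perp\D^pu\|^2\big).
\]
Together with \eqref{noncrit}, this proves \eqref{ind}.

On the spectrum of $Pu-u[A]$ we have $\varrho\ge1/(8\sigma)$. Therefore
\be
\|u'\|_{2m-2}\le C\sigma^2R\log L=o(\sigma).\label{uprime}
\ee
This improves \eqref{boot1}, which consequently holds on all of $[0,T_1]$.

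\smallskip
\textit{Step 4. The equation for the amplitudes.} Put $\mu=\beta\sigma^2$. Applying $\Pi$ to \eqref{equ}, we find
\[
\mu\partial_T^2A_j+\partial_TA_j=-\Big(1-i\sigma\partial_j-\frac{\sigma^2}4\Delta\Big)\Big[\Big(i\partial_j+\frac\sigma4\Delta\Big)^2A_j+(\Pi f(u))_j\Big]=:g_j(A)+\Res'_j.
\]
The function $f(u[A])$ is a finite sum of waves $e^{ik\cdot y}$, $k\in\Lambda^*$, multiplied by polynomials in $A$ and $\bar A$. These polynomials are $O(R)$ in $H^{2m}$, and the coefficient of $e^{ik_j\cdot y}$ is $V'_j(A)$. Hence $\Pi f(u[A])-V'(A)=O(\sigma^2R)$ in $H^{2m-2}$. By \eqref{uprime} and the Leibniz formula, $\Pi(f(u)-f(u[A]))$ is $O(\sigma^2R\log L)$ in $H^2$ and $O(\sigma^2R^2\log L)$ in $H^{2m-2}$. As $m+11\le2m$, we obtain
\[
\|\Res'\|\le C\sigma\|\nabla A\|_{H^2}+C\sigma^2R\log L,\qquad\|\Res'\|_{H^{m+5}}\le C.
\]
If $\beta=0$, then $\Res=\Res'$. Otherwise
\[
\partial_TA(T)=\int_0^T\mu^{-1}e^{-(T-T')/\mu}\big(g(A)+\Res'\big)(T')\,dT'.
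\]
In particular $\|\partial_TA\|_{H^{m+5}}\le CR$. Hence $g(A)$ is Lipschitz in time, with constant $CR$ in $L^2$ and $CR^2$ in $H^{m+3}$. Since $\mu R^2\to0$, the integral formula gives
\[
\Res(T)=-e^{-T/\mu}g(A(0))+\int_0^T\mu^{-1}e^{-(T-T')/\mu}\Res'(T')\,dT'+\Res'',
\]
with $\|\Res''\|\le C\mu R$ and $\|\Res''\|_{H^{m+3}}\le C$. The function $T\mapsto\|\nabla A\|_{H^2}$ has Lipschitz constant $CR$, so \eqref{res} follows. In both cases $\|\Res\|_{C^{m+1}}\le C$.

Finally, apply Lemma \ref{lin} with $p=\infty$ to $Z=\nabla^{m+1}A$ and $H=DV'(A)$. Both $F$ and $\eta_h*Z$ are bounded, and this gives the second bound in \eqref{gain}.
\end{proof}

\section{Minimizing dislocation cores}
\noindent
In this section all fields are defined on $\R^2$, are bounded, and satisfy $\partial_jA_j\in L^2_{loc}$. For $b\in\Lambda$, let $\A_b$ be the class of fields which have the form $A=e^{i\bk U_b}e^w$ outside some ball, where
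\[
w\text{ is continuous},\qquad\psi\in L^\infty,\qquad z\in L^2,\qquad\vartheta\in\dot H^1+L^2.
\]
For such a field, \eqref{linear} gives $\mathsf{e}(A)=|s|^2+2\sum_j\partial_j(s_j\vartheta_j)+O(|z|^2+|x|^{-4})$. Also, $\nn_\rho\to0$ as $\rho\to\infty$, by \eqref{nsum}. In view of \eqref{flux}, the \emph{core energy}
\[
\gamma(A)=\lim_{\rho\to\infty}\big(\E(A;B_\rho)-K_b\log\rho\big)
\]
exists. The class $\A_b$ is invariant under translations, dilations and phase shifts, and $\gamma$ is invariant under translations and phase shifts.

\begin{theorem}\label{core}
There exists $r_0\in(0,15/2)$ such that the following holds for $r\in(r_0,15/2)$ and every shortest vector $b$.

(i) The functional $\gamma$ attains its minimum $\gamma_*$ on $\A_b$, and $\gamma_*$ does not depend on $b$.

(ii) The set of minimizers is bounded in $C^p(\R^2)$ for every $p$. If each minimizer is translated so that one of its components vanishes at the origin, then
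\[
\dist(A(x),\M)+|\nabla A(x)|\to0\qquad\text{as }|x|\to\infty,
\]
uniformly over all minimizers.
\end{theorem}

The basic step is a compactness lemma. It is the only place where we use that $r$ is close to $15/2$. A field is a \emph{local minimizer} if it minimizes $\E(\cdot;B_\rho)$, for every $\rho$, among the fields that agree with it outside $B_\rho$. A sequence is \emph{asymptotically minimizing} if it has this property up to an error $o(1)$, for every fixed $\rho$.

Let $\mathcal S$ be the set of local minimizers with $|A_j|\le1$ and $\int V(A)\le K/2$. Its elements solve $g(A)=0$. Hence they satisfy $|\partial_j^2A_j|\le45$ and $|\partial_jA_j|\le50$.

\begin{lemma}\label{compact}
There exists $r_0\in(0,15/2)$ with the following property. Let $r\in(r_0,15/2)$, and let $A^n$ be an asymptotically minimizing sequence with
\[
|A_j^n|\le1,\qquad|\partial_jA_j^n|\le50,\qquad\limsup_n\int_{\R^2}V(A^n)\le K/2.
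\]
Then, after suitable rotations and along a subsequence, $A^n$ converges in $L^2_{loc}$ to an element of $\mathcal S$.
\end{lemma}
\begin{proof}
We assume $0<d\le1/8$. The constants in this proof are independent of $d$.

\smallskip
\textit{Step 1. Weak limits.} Apply any sequence of rotations. Pass to a subsequence along which every polynomial in $A^n$ and $\bar A^n$ converges weakly, and denote weak limits by $\mathbb{E}$. Put
\[
A=\mathbb{E}A^n,\qquad Z^n=A^n-A,\qquad v_j=(\mathbb{E}|Z_j^n|^2)^{1/2}.
\]
A polynomial in $A_j^n$ and its conjugate has a bounded derivative in the direction $k_j$. By the div--curl lemma \cite{Ta}, the weak limit of a product of two such polynomials with different indices is the product of the weak limits. Thus
\[
\mathbb{E}(A_1^nA_2^nA_3^n)=A_1A_2A_3+\mathbb{E}(Z_1^nZ_2^nZ_3^n),\qquad|\mathbb{E}(Z_1^nZ_2^nZ_3^n)|\le(\mathbb{E}|Z_1^nZ_2^n|^2)^{1/2}v_3=v_1v_2v_3.
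\]
Also $\mathbb{E}(|A_j^n|^2|A_l^n|^2)\ge(|A_j|^2+v_j^2)(|A_l|^2+v_l^2)$, with equality for $j\ne l$. Therefore
\[
\mathbb{E}V(A^n)\ge V(A)+V(v)-V(0)+3|A|^2|v|^2.
\]
Now $V(v)-V(0)=V_\circ(v)-d|v|^2+2dv_1v_2v_3\ge-d|v|^2$, so that
\be
\mathbb{E}V(A^n)\ge V(A)+(3|A|^2-d)|v|^2.\label{jensen}
\ee
The same inequality holds for $V_\circ$, with $d=0$. Together with \eqref{Vlow}, it gives
\be
V_\circ(A)\le2\,\mathbb{E}V(A^n),\qquad\int V_\circ(A)\le K.\label{Vcirc}
\ee

\smallskip
\textit{Step 2. The weak limit is mostly solid or mostly liquid.} Let $P_j$ be the truncation of $2|A_j|-\frac12$ to the interval $[0,1]$. By \eqref{Vlow} and the bound on $\partial_jA_j$,
\be
|\partial_jP_j|+|P_j-P_l|+P_j(1-P_j)\le CV_\circ(A),\qquad|A|^2\le C(P_j+V_\circ(A)).\label{Pj}
\ee
Decompose a translation of length at most $1$ along $k_1$ and $k_2$. We estimate the first part by means of $P_1$, and the second part by means of $P_2$. This yields, on every ball,
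\be
\int_{B_\rho(x_0)}\big(|\nabla(\eta*P_1)|+|\eta*P_1-P_j|\big)\le C\int_{B_{\rho+5}(x_0)}V_\circ(A).\label{BV}
\ee
By the Sobolev inequality for functions with integrable gradient, there is a constant $p_\infty$ such that $\|P_j-p_\infty\|\le C_1$ for all $j$. Since $P_j(1-P_j)$ is integrable, $p_\infty$ is $0$ or $1$.

\smallskip
\textit{Step 3. The rotations can be chosen so that $p_\infty=1$.} Fix $\rho_1\ge1$ with $\pi\rho_1^2>4C_1^2$. The function $\mathbb{E}V(A^n)$ is integrable and is not affected by rotations. Given $\delta>0$, we can thus choose $x_0$ so that its integral over $B_{\rho_1+5}(x_0)$ is at most $\delta$.

Let $f_j=\eta(\cdot-x_0)A_j^n$. Recall that $A_1A_2A_3=1$ on $\M$. If $\delta$ is small, depending on $d$, then \eqref{Vlow} gives $|\int f_1f_2f_3|\ge\frac12\int\eta^3$ for large $n$. For $l=2,3$, let $F_l(p)$ be the integral of $|\hat f_l|$ over the line $k_1\cdot q=p$. Since $k_l\cdot q$ is a coordinate on this line, the Cauchy--Schwarz inequality gives $\|F_l\|_{L^2(\R)}\le C(\|f_l\|+\|\partial_lf_l\|)\le C$. Hence
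\[
\int_{|k_1\cdot q|\le\lambda}|\widehat{f_2f_3}|\le C\iint_{|p+p'|\le\lambda}F_2(p)F_3(p')\,dp\,dp'\le C\lambda.
\]
On $|k_1\cdot q|>\lambda$, the $L^2$ norm of $\hat f_1$ is at most $C/\lambda$. It follows that
\[
\Big|\int f_1f_2f_3\Big|\le C\lambda\|\hat f_1\|_{L^\infty}+\frac C\lambda.
\]
Taking $\lambda$ large, we find $q_n$ with $|\hat f_1(q_n)|\ge c$. The numbers $k_1\cdot q_n$ are bounded, because $\partial_1f_1$ is bounded in $L^1$. We choose the rotation that removes the component of $q_n$ along $k_1^\perp$. The weak limit $A$ of the rotated sequence then satisfies $\int_{B_1(x_0)}|A|^2\ge c$, with $c$ independent of $\delta$.

By \eqref{Vcirc}, \eqref{BV} and Poincar\'e's inequality, $P_1$ lies within $C\delta$ of a constant $p\in[0,1]$ in $L^1(B_{\rho_1}(x_0))$. By \eqref{Pj}, we have $p(1-p)\le C\delta$ and $p\ge c-C\delta$. Thus $p$ is close to $1$ when $\delta$ is small. Then $\|P_1\|>C_1$, and so $p_\infty=1$.

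\smallskip
\textit{Step 4. Removing the oscillations.} We now know that each set $\{|A_l|\le\frac12\}$ has area at most $4C_1^2$. Let $S=\{|A|\le\frac14\}$. Outside $S$, \eqref{jensen} gives $|v|^2\le16\,\mathbb{E}V(A^n)$. Hence $v\in L^2$.

If $x\in S$, then $|A_l|\le\frac12$ on the segment from $x$ to $x+k_l/200$. Taking $l\ne j$, we see that almost every line in the direction $k_j$ meets $S$ in a set of length at most a constant $C_2$. We apply Poincar\'e's inequality on intervals of length $2C_2$ of these lines and obtain
\be
\int_{B_{\rho-2C_2}}|Z_j^n|^2\le C_3\int_{B_\rho}\big(|\partial_jZ_j^n|^2+3|A|^2|Z_j^n|^2\big).\label{poinc}
\ee

Let $\zeta$ be a cutoff function at scale $\rho$, equal to $0$ on $B_\rho$ and to $1$ outside $B_{2\rho}$. We compare $A^n$ with $A+\zeta Z^n$. In the gradient terms, the products of $\partial_jA_j$ with $\partial_jZ_j^n$ and with $\partial_j(\zeta Z_j^n)$ disappear in the limit. Integration by parts gives
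\[
\int_{B_{2\rho}}|\partial_j(\zeta Z_j^n)|^2=\int_{B_{2\rho}}\big(\zeta^2|\partial_jZ_j^n|^2-\zeta\,\partial_j^2\zeta\,|Z_j^n|^2\big).
\]
On $D_\rho$, both $\mathbb{E}V(A^n)$ and $\mathbb{E}V(A+\zeta Z^n)$ equal $V(A)+O(|v|^2)$, since $\mathbb{E}Z^n=0$. Asymptotic minimality and \eqref{jensen} thus imply
\be
\limsup_n\sum_j\int_{B_\rho}|\partial_jZ_j^n|^2+\int_{B_\rho}(3|A|^2-d)|v|^2\le C\int_{D_\rho}|v|^2.\label{compare}
\ee
Combining this with \eqref{poinc} and letting $\rho\to\infty$, we get $\|v\|^2\le C_3d\|v\|^2$.

We choose $r_0$ so that $d<\min(1/8,1/C_3)$. Then $v=0$, and \eqref{compare} shows that $\partial_jZ_j^n\to0$ in $L^2_{loc}$ as well. Adding a fixed compactly supported field to $A^n$ and passing to the limit, we see that $A$ is a local minimizer. By Fatou's lemma, $A\in\mathcal S$.
\end{proof}

From now on we fix $r\in(r_0,15/2)$. The fields $e^{i\bk(\bc+\omega x^\perp)}$ will be called \emph{trivial}.

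\begin{lemma}\label{structure}
(i) The elements of $\mathcal S$ are continuous. Every sequence in $\mathcal S$ has a subsequence which, after rotations, converges locally uniformly to an element of $\mathcal S$.

(ii) A local minimizer $A\in\A_b$ minimizes $\gamma$ on $\A_b$ and satisfies $\int V(A)=K_b/2$.

(iii) After a rotation, a nontrivial $A\in\mathcal S$ belongs to $\A_b$ for some shortest vector $b$. In particular, $\int V(A)=K/2$.
\end{lemma}
\begin{proof}
(i) Let $Z$ be the difference of two elements of $\mathcal S$. By \eqref{convex} and Kato's inequality,
\[
|Z_j|\le C\sum_{l\ne j}(r-\partial_j^2)^{-1}|Z_l|.
\]
For $l\ne j$, the operator $(r-\partial_j^2)^{-1}(r-\partial_l^2)^{-1}$ has a bounded and exponentially decaying kernel on $\R^2$. Iterating once, we obtain
\[
|Z(x)|\le C\int e^{-c|x-x'|}|Z(x')|\,dx'.
\]
Applied to a field and its translates, this proves continuity. It also shows that the convergence in Lemma \ref{compact} is locally uniform for sequences in $\mathcal S$.

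\smallskip
(ii) Let $A'\in\A_b$. Given a large $\rho$, shift the phase of $A'$ so that the optimal constants $\bc$ in $\nn_\rho$ agree for $A$ and $A'$. On $D_\rho$, interpolate between $w'$ and $w$ with a cutoff function. The interpolated field has $\|z\|_{L^2(D_\rho)}=o(1)$ as $\rho\to\infty$. Hence its energy on $D_\rho$ is $K_b\log2+o(1)$, as is that of $A$. By local minimality, $\gamma(A)\le\gamma(A')$. Finally,
\[
\gamma(A(\lambda\,\cdot))=\gamma(A)+K_b\log\lambda+(\lambda^{-2}-1)\int V(A)
\]
is minimal at $\lambda=1$. This gives $\int V(A)=K_b/2$.

\smallskip
(iii) Let $A\in\mathcal S$. Applying (i) to translates of $A$, and using $\int V(A)<\infty$, we see that $V(A(x))\to0$ as $|x|\to\infty$. Then $\partial_j^2A_j\to0$ by the equation, and hence $\partial_jA_j\to0$.

Choose $\rho_0\ge2$ so that $\dist(A,\M)\le\delta_0$ outside $B_{\rho_0}$. The winding numbers of the components have sum zero. Hence $A=e^{i\bk U_b}e^w$ there, for some $b\in\Lambda$ and a continuous $w$ with $\varphi$ small. By \eqref{Vlow}, $\psi$ and $\varphi$ belong to $L^2$. We extend $\vartheta$ to $\R^2$ by multiplying it by a cutoff function equal to $0$ on $B_{\rho_0}$ and to $1$ outside $B_{2\rho_0}$.

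The currents $J_j=\Im(\bar A_j\partial_jA_j)$ are bounded, and the equation gives $\partial_jJ_j=\kappa\Im(A_1A_2A_3)$. Outside $B_{2\rho_0}$ we have $J_j=e^{2\psi_j}(s_j+\partial_j\vartheta_j)$. Therefore
\[
h_j:=J_j-\eta*s_j-\partial_j\vartheta_j\in L^2.
\]
The function $h_0:=\partial_j(J_j-\eta*s_j)$ is independent of $j$ and belongs to $L^2$. Thus
\[
\mathbb{D}^*\mathbb{D}\vartheta=\mathbb{D}^*\big(-(h_j)_j,\ \varphi-h_0\big).
\]
The symbol of $\mathbb{D}$ is injective for $q\ne0$. So, away from the origin, the Fourier transform of $\mathbb{D}\vartheta$ is a pointwise orthogonal projection of an $L^2$ function. Hence $\mathbb{D}\vartheta$ is the sum of an $L^2$ function and a polynomial. The polynomial vanishes, because $\mathbb{D}\vartheta\to0$ at infinity. We record that
\be
\|\mathbb{D}\vartheta\|\le C,\quad\text{where $C$ depends only on $r$, $\rho_0$ and }\sup_{D_{\rho_0}}|\vartheta|.\label{liouville}
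\ee
Outside $B_{2\rho_0}$, the equation also gives
\[
\partial_j^2|A_j|=|A_j|(s_j+\partial_j\vartheta_j)^2+O(V^{1/2})\in L^2.
\]
As $1-|A_j|\in L^2$, we get $\partial_j\psi_j\in L^2$. By Lemma \ref{korn}, a rotation of $A$ lies in $\A_b$.

Now (ii) gives $K_b\le K$, so $b$ is zero or a shortest vector. If $b=0$, then $V(A)\equiv0$ and $\partial_jA_j=0$. In that case $A$ has a global phase with $\mathbb{D}\vartheta=0$, and $A$ is trivial by Lemma \ref{korn}.
\end{proof}

\textbf{Proof of Theorem \ref{core}}. \textit{Step 1. Existence.} We use Struwe's monotonicity argument \cite{St}. Let $I(\rho)$ be the infimum of $\E(A;B_\rho)$ among the fields equal to $e^{i\bk U_b}$ outside $B_\rho$. Rescaling to $B_1$ shows that $I$ is a nondecreasing concave function of $\rho^2$. Also $I(\rho')\le I(\rho)+K\log(\rho'/\rho)$ for $\rho'>\rho$. For every admissible $A$ and every $\lambda>0$,
\[
I(\lambda\rho)\le\E(A;B_\rho)+(\lambda^2-1)\int V(A).
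\]
Hence, if $I$ is differentiable at $\rho$, then $2\int V\to\rho I'(\rho)\le K$ along every minimizing sequence.

By truncation we may assume that $|A_j|\le1$. We then minimize successively in $A_1$, $A_2$ and $A_3$, each time keeping the other two components fixed. These problems are strictly convex by \eqref{convex}, and their solutions are bounded by $1$, again by truncation. They satisfy $|\partial_j^2A_j|\le45$ in $B_\rho$. It follows that $|\partial_jA_j|\le50$ when $\rho$ is large. On chords of length at least $1$ we use $|A_j|\le1$ for this. On shorter chords we use the small slope of the boundary data.

We thus obtain $\rho_n\to\infty$ and fields $A^n$ which satisfy the bounds of Lemma \ref{compact} and $\E(A^n;B_{\rho_n})\le I(\rho_n)+1/n$. For $\rho'_n=\rho_n+\rho_n^{1/2}$ we still have $\E(A^n;B_{\rho'_n})\le I(\rho'_n)+o(1)$. Hence Lemma \ref{compact} applies to $A^n(\cdot+x_n)$ whenever $|x_n|\le\rho_n+10$.

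Suppose that all the limits obtained in this way are trivial. Then, on each ball $B_3(x)$ with $x\in\mathbb{Z}^2\cap B_{\rho_n+10}$, the field $A^n$ is within $o(1)$ of a trivial field in $L^2$, uniformly in $x$. Two trivial fields that are close in $L^2$ on a unit ball are uniformly close on any fixed larger ball, because their components differ by plane wave factors. We patch the trivial fields with a partition of unity. The result is a continuous field on $\bar B_{\rho_n+8}$ whose components do not vanish, and which is close to $e^{i\bk U_b}$ on the boundary. This contradicts $b\ne0$.

Therefore $\mathcal S$ contains a nontrivial field. By Lemma \ref{structure}, $\gamma$ attains its minimum on $\A_{b'}$ for some shortest vector $b'$. The energy is invariant under complex conjugation, and under turning the plane by $2\pi/3$ combined with a cyclic permutation of the components. These symmetries act transitively on the shortest vectors, and (i) follows.

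\smallskip
\textit{Step 2. Compactness.} A minimizer of $\gamma$ is a local minimizer, and it satisfies $|A_j|\le1$ by truncation. By Lemma \ref{structure}(ii), it belongs to $\mathcal S$. One of its components has a zero, since $b\ne0$.

Let $A^n$ be minimizers with such a zero at the origin. After rotations by $\omega_n$, a subsequence converges locally uniformly to a nontrivial $A\in\mathcal S$. As $\int V(A)=K/2=\int V(A^n)$, we have $V(A^n)\to V(A)$ in $L^1(\R^2)$. Hence all limits of rotated translates $A^n(\cdot+x_n)$ with $|x_n|\to\infty$ are trivial. In particular, the radius $\rho_0$ in \eqref{liouville} can be taken independent of $n$.

Thus \eqref{liouville} holds uniformly for the extended phases $\tilde\vartheta^n$ of the rotated fields. Since $A^n\in\A_b$, Lemma \ref{korn} shows that $\vartheta^n:=\tilde\vartheta^n-\omega_n\bk x^\perp$ is bounded in $\dot H^1+L^2$. Consequently,
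\be
\min_{p\in\R^3}\|\vartheta^n-p\|_{L^2(B_\rho(x))}\le C\rho\qquad\text{for all }x\in\R^2,\ \rho\ge1.\label{osc}
\ee
As $\tilde\vartheta^n=0$ on $B_{\rho_0}$, the sequence $\omega_n$ is bounded.

Now let $|x_n|\to\infty$. Along a subsequence, there are rotations $\omega_n'$ after which $A^n(\cdot+x_n)$ converges locally uniformly to a constant. By \eqref{osc}, $\limsup|\omega'_n|\le C/\rho$ for every $\rho$. So $\omega_n'\to0$, and $A^n(\cdot+x_n)$ itself converges to a constant in $\M$.

We have shown that the family of all translates of all minimizers is precompact for locally uniform convergence. It therefore has a common modulus of continuity. Corollary \ref{smooth} gives the bounds in $C^p$, and the convergence to constants gives the uniform decay. $\square$

\section{Expansion of the energy}
\noindent
We return to the torus $\T_R$. Throughout this section, $\xi/R$ stays in a compact set of configurations.

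\begin{theorem}\label{expansion}
There exist $\Theta_*,\rho_*>0$ with the following properties. Let $A$ be a sequence of fields, bounded in $C^{m+1}(\T_R)$, with cores of a fixed radius at $\xi$, where $\xi/R\to a$.

(i) We have $\E(A)\ge N(K\ell+\gamma_*)+W(a)+o(1)$.

(ii) Suppose that
\be
\E(A)=N(K\ell+\gamma_*)+W(a)+o(1).\label{wp}
\ee
Then, for large $R$, $\|A\|_{C^m}\le\Theta_*-1$ and $A$ has cores of radius $\rho_*/2$ at its centers, with $\delta_0/2$ in place of $\delta_0$.

(iii) For every $a$ there exists such a sequence which satisfies \eqref{wp} and is bounded in every $C^p$.
\end{theorem}

\begin{definition}
A sequence as in Theorem \ref{expansion}(iii) is called \emph{well prepared at $a$}.
\end{definition}

We start with a lower bound for a field with $\|A\|_{C^m}\le\Theta$ and cores of radius $\rho_0$. Increasing $\rho_0$, we may assume that $\Sigma$ lies in the ball of convexity of $\W$ on $\Omega_{\rho_0}$. By convexity, \eqref{linear} and \eqref{flux}, for every fixed $\rho\ge\rho_0$ we have
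\be
\E(A;\Omega_\rho)\ge NK\log\frac R\rho+W(\xi/R)+c\|z\|^2_{L^2(\Omega_\rho)}-C\nn_\rho-\frac C{\rho^2}+o(1).\label{outer}
\ee
The constants $c$ and $C$ do not depend on $\rho$. At $\rho=\rho_0$ we have $\nn_\rho\le C$.

On the annuli $\xi_i+D_{\rho_0}$ we interpolate between $w$ and the constants $i\bk\bc$ that are optimal in $\nn_{\rho_0}$. From now on, $w$ denotes the resulting function on the whole torus. It is unchanged on $\Omega_{2\rho_0}$, and $\nabla w$ and $\nabla^2w$ are bounded. Then \eqref{outer} gives
\be
\E(A)\ge NK\ell+c\|z\|^2-C.\label{coercive}
\ee

\textbf{Proof of Theorem \ref{expansion}}. (i) We may assume that $\E(A)-NK\ell$ converges to a finite limit. Then $\|z\|\le C$, and $\vartheta$ is bounded in $\dot H^1+L^2$ by Lemma \ref{korn}. Along a subsequence, $A(\cdot+\xi_i)\to A^{(i)}$ in $C^m_{loc}$. On bounded sets, $A^*(\cdot+\xi_i)$ agrees with $e^{i\bk U_{b_i}}$ up to a phase shift and an error $O(1/R)$. By weak lower semicontinuity, $A^{(i)}\in\A_{b_i}$.

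We add the energy of the discs to \eqref{outer}, and we let first $R\to\infty$ and then $\rho\to\infty$. Since $\nn_\rho\to0$ for each $A^{(i)}$, we obtain
\be
\lim\big(\E(A)-NK\ell\big)\ge\sum_i\gamma(A^{(i)})+W(a)+c\lim_{\rho\to\infty}\limsup_{R\to\infty}\|z\|^2_{L^2(\Omega_\rho)}.\label{liminf}
\ee
This proves (i).

(ii) Under \eqref{wp}, each $A^{(i)}$ is a minimizer, and the last term of \eqref{liminf} vanishes. Consider points $x_R$ with $\dd(x_R)\to\infty$. Any limit of $A(\cdot+x_R)$ in $C^m_{loc}$ has $z=0$ and a phase in $\dot H^1+L^2$. It is therefore a constant in $\M$. Thus every local limit of $A$ is either a minimizer or such a constant.

By Theorem \ref{core}, we can choose $\Theta_*$ so that these fields have $C^m$ norm at most $\Theta_*-2$. We can also choose $\rho_*$ so that every minimizer satisfies \eqref{small}, with $\delta_0/4$, outside the disc of radius $\rho_*/4$ around its center. This gives (ii).

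(iii) For each $i$, take a minimizer in $\A_{b_i}$. Join a phase shift of it to $e^{i\bk U_{b_i}}$ across $D_\rho$, as in the proof of Lemma \ref{structure}(ii), and call the result $A^{i,\rho}$. Then $\gamma(A^{i,\rho})\to\gamma_*$ as $\rho\to\infty$. Since $\nabla w\to0$ at infinity, we have $w=o(\rho)$ on $D_\rho$ after the phase shift. So the fields $A^{i,\rho}$ are bounded in every $C^p$, and they satisfy \eqref{small} with $\delta_0/2$ outside a fixed disc.

With $\xi=Ra$, define
\[
A(x)=e^{i\bk(U_a(x/R)-U_{b_i}(x-\xi_i))}A^{i,\rho}(x-\xi_i)\qquad\text{on }B_{2\rho}(\xi_i),
\]
and put $A=A^*$ elsewhere. For fixed $\rho$, we have $\E(A)-NK\ell\to\sum_i\gamma(A^{i,\rho})+W(a)$. It remains to let $\rho$ tend to infinity slowly with $R$. $\square$

\medskip
The law of motion involves the full gradient of $A$, which the energy does not control. We recover it from the size of $g(A)$. Put
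\[
G=R\|g(A)\|,\qquad X=\|\nabla w\|,\qquad X_0^2=\int_{\Omega_\ell}\big(|z|^2+|\nabla w|^2\big).
\]

\begin{lemma}\label{far}
Let $\|A\|_{C^m}\le\Theta$, let $A$ have cores of radius $\rho_0$, and let $\E(A)\le NK\ell+C$. Then, for large $R$,
\be
X^2\le C(1+G^{1/2}),\qquad X_0^2\le C(1+G^{1/2})\Big(\frac1{\log\ell}+G\Big)^{1/2}.\label{XX}
\ee
\end{lemma}
\begin{proof}
By \eqref{coercive}, $\|z\|\le C$. On $\Omega_{2\rho_0}$ we have
\be
\nabla A=A\,(i\bk\nabla U+\nabla w),\qquad U=U_{\xi/R}(\cdot/R).\label{gradA}
\ee
Since $\nabla w$ is bounded, $\|\nabla A\|_{L^4}^2\le C(1+X)$. Cutting off $iA\,\bk\nabla U$ near the cores, we can write $\nabla A=Y+Y'$ with $\|\nabla Y\|+\|Y'\|\le C(1+X)$. Hence $\|\eta_h*\nabla^2A\|\le C_h(1+X)$. Moreover,
\[
\|\nabla^2g(A)\|^2\le C\|g(A)\|\,\|\nabla^4g(A)\|\le CG.
\]
We apply the stationary case of Lemma \ref{lin}, with $p=2$, to $Z=\nabla^2A$ and $F=-\nabla^2g(A)+O(|\nabla A|^2)$. Together with \eqref{gradA}, this gives
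\[
\|\nabla^2A\|+\|\nabla^2w\|\le C(1+X+G^{1/2}).
\]
On the other hand, $X^2\le C(1+\|\nabla^2w\|)$ by \eqref{korn2}. Therefore
\be
X^2+\|\nabla^2w\|\le C(1+G^{1/2}).\label{H2}
\ee

By \eqref{nsum}, there is a dyadic $\rho\in[\ell^{1/2},\ell/2]$ with $\nn_\rho^2\le C/\log\ell$. Let $\tilde w$ be obtained from $w$ by interpolating, on the annuli $\xi_i+D_\rho$, to the constants $i\bk\bc$ that are optimal in $\nn_\rho$. Let $\tilde z$ be the corresponding vector. Its $L^2$ norm on these annuli is at most $C\nn_\rho$.

The variation $Ae^{h\tilde w}$ is a phase shift inside the discs $B_\rho(\xi_i)$. Differentiating its energy at $h=0$, and using \eqref{korn2} and the invariance under phase shifts, we get for a suitable $\bc$
\[
\int_{\Omega_\rho}\nabla\W(\Sigma+z)\cdot\tilde z=-2\big(g(A),A(\tilde w-i\bk\bc)\big)\le CG.
\]
The flux in \eqref{flux} vanishes for $\tilde w$. Hence \eqref{linear} gives $\int_{\Omega_\rho}\nabla\W(\Sigma)\cdot\tilde z=O(1/\rho)$. Finally, $(\nabla\W(\Sigma+z)-\nabla\W(\Sigma))\cdot\tilde z$ is at least $c|z|^2$ on $\Omega_{2\rho}$, and at least $-C|z||\tilde z|$ on the annuli. Thus
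\[
\|\tilde z\|^2\le C\Big(\nn_\rho^2+\frac1\rho+G\Big)\le C\Big(\frac1{\log\ell}+G\Big).
\]
By \eqref{H2}, $\|\tilde z\|+\|\nabla^2\tilde w\|\le C(1+G^{1/2})$. Since $\tilde w=w$ on $\Omega_\ell$, the second estimate follows from \eqref{korn2} applied to $\tilde w$.
\end{proof}

\section{Convergence to the Peach--Koehler dynamics}
\noindent
We can now state and prove the main result. Recall that the drag tensors $\B_b$ are given by \eqref{drag}.

\begin{theorem}\label{main}
Let $\beta\ge0$ and $r\in(r_0,15/2)$, and assume \eqref{param} and \eqref{window}. Let $a(\tau)$, $0\le\tau\le\bar\tau$, be a solution without collisions of
\be
\B_{b_i}\frac{da_i}{d\tau}=-\nabla_{a_i}W(a),\qquad i=1,\dots,N.\label{law}
\ee
Let $A^0$ be well prepared at $a(0)$. Let $\phi=\bar\phi+\sigma u$ be the solution of \eqref{mpfc} with the initial data \eqref{data}, and let $A=\Pi u$. Then, for large $R$ and at all times
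\[
t=\frac\tau4L^2\log R,\qquad0\le\tau\le\bar\tau,
\]
we have $\|\phi-\bar\phi-\sigma u[A]\|_{L^\infty}\le\sigma^2$ and $\|A\|_{C^m}\le\Theta_*$, and $A$ has cores of radius $\rho_*$ at its centers $\xi(\tau)$. Moreover, uniformly on $[0,\bar\tau]$,
\be
\frac{\xi(\tau)}R\to a(\tau),\qquad\E(A)-N(K\log R+\gamma_*)\to W(a(\tau)).\label{conv}
\ee
\end{theorem}

\begin{remark}
In the original variables, the $i$th dislocation lies at $La_i(\tau)+o(L)$, and its core has radius at most $2\rho_*/\sigma$. The elastic energy density $4\sigma^2|s|^2$ corresponds to Lam\'e moduli equal to $3\sigma^2$, and to the force $-4\sigma^2L^{-1}\nabla_{a_i}W$. The tensor $\B_{b_i}$ has the eigenvalue $40\pi/9$ along $b_i$ and the eigenvalue $8\pi$ along $b_i^\perp$. Hence \eqref{law} is the law \eqref{phys}. By Theorem \ref{expansion}(iii), every collision-free solution of \eqref{law} is realized by solutions of \eqref{mpfc}.
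\end{remark}

\textbf{Proof of Theorem \ref{main}}. Fix $\delta_1>0$ so small that the discs $B_{4\delta_1}(a_i(\tau))$ are embedded and disjoint for all $\tau$. Let $[0,\tau_1]$ be the maximal subinterval of $[0,\bar\tau]$ on which $A$ has cores of radius $\rho_*$ at its centers $\xi$, and
\be
\|A\|_{C^m}\le\Theta_*,\qquad|\xi/R-a(\tau)|\le\delta_1,\qquad\E(A)\le\E(A(0))+1.\label{boot}
\ee
By Theorem \ref{expansion}(ii), $\tau_1>0$ for large $R$. Proposition \ref{cluster}, estimate \eqref{coercive} and Lemma \ref{far} apply on $[0,\tau_1]$, with a fixed $\rho_0\ge\rho_*$. We denote by $o_p$ any function of $\tau$ that tends to $0$ in $L^p(0,\tau_1)$.

\smallskip
\textit{Step 1. Dissipation.} By \eqref{gradA} and \eqref{XX}, $\|\nabla A\|\le C(\ell^{1/2}+X)\le C\ell^{1/2}(1+G)$. Interpolating with $\|A\|_{H^m}\le CR$, we get
\[
\|\nabla A\|_{H^2}\le CR^{2/(m-1)}\ell^{1/2}(1+G).
\]
We insert this in \eqref{res}. Since $R\le C\sigma^{1-2\alpha}$, condition \eqref{m} gives $\sigma R^{1+2/(m-1)}\ell\to0$. Also $\ell^{1/2}\sigma^2R^2\log L\to0$. For the initial layer we have
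\[
\int_0^\infty\ell R^4e^{-2T/(\beta\sigma^2)}d\tau=\frac12\beta\sigma^2R^2\to0.
\]
Hence
\be
\ell^{1/2}R\|\Res\|\le o(1)\,G+o_2.\label{res2}
\ee
The energy satisfies
\[
\frac{d\E}{d\tau}=-2\ell G^2-2\ell R^2(g(A),\Res),
\]
and $\E(A(0))-\E(A)\le C$ by \eqref{coercive}. It follows from \eqref{res2} that $\ell^{1/2}G$ is bounded in $L^2(0,\tau_1)$. Using \eqref{res2} again, together with \eqref{XX}, we conclude that
\be
\ell^{1/2}G,\quad\ell^{1/2}R\|\partial_TA\|\quad\text{and}\quad X\quad\text{are bounded in }L^2(0,\tau_1),\label{bdd}
\ee
\be
\ell^{1/2}R\|\Res\|=o_2,\qquad X_0=o_2,\qquad\frac{d\E}{d\tau}=-2\ell G^2+o_1.\label{smallterms}
\ee

\smallskip
\textit{Step 2. The force.} Let $\chi$ be a radial cutoff function, equal to $1$ on $B_{\delta_1}$ and supported in $B_{2\delta_1}$. Put $\chi_i=\chi((x-\xi_i)/R)$. For $Y\in\R^2$, integration by parts gives
\[
2\big(g(A),\chi_i\nabla_YA\big)=\int\Big(\mathsf{e}(A)\nabla_Y\chi_i-2\sum_j\Re\big(\overline{\partial_jA_j}\,\nabla_YA_j\big)\partial_j\chi_i\Big).
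\]
The support of $\nabla\chi_i$ lies in $\Omega_\ell$, and there $|\nabla\chi_i|+|\nabla U|\le C/R$. By \eqref{gradA}, replacing $A$ by $A^*$ on the right-hand side produces an error of at most $C|Y|(X_0+X_0^2)/R$. By \eqref{eshelby} and \eqref{smallterms}, uniformly for bounded $Y$,
\be
2R\big(g(A),\chi_i\nabla_YA\big)=\nabla_{a_i}W(\xi/R)\cdot Y+o_1.\label{force}
\ee
Since $R\|\Res\|\,\|\nabla A\|=o_1$, the same formula holds with $\partial_TA$ in place of $g(A)$.

\smallskip
\textit{Step 3. The drag.} Regard $A_j$ as a map into $\R^2$. Then
\[
\partial_T\big(\varpi(A_j)\det\nabla A_j\big)=\operatorname{div}\big(\varpi(A_j)\operatorname{adj}(\nabla A_j)\,\partial_TA_j\big).
\]
The field under the divergence is supported in the cores. By \eqref{center}, the velocity $\dot\xi=d\xi/dT$ therefore satisfies
\be
|\dot\xi|\le C\|\partial_TA\|.\label{speed}
\ee

On the annulus $2\rho_0\le|x-\xi_i|\le2\delta_1R$, the phase of $A$ has the form
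\[
\bk U_{b_i}(x-\xi_i(T))+\hat\vartheta(x,T),
\]
where $\hat\vartheta$ is single valued and $C^1$ in $(x,T)$. At each time, $\nabla(\hat\vartheta-\vartheta)=O(1/R)$. Let $\zeta$ be a radial cutoff function, equal to $0$ on $B_{2\rho_0}$ and to $1$ outside $B_{3\rho_0}$. Define
\[
\Xi(x)=\chi(x/R)\,\zeta(x)\,\bk\nabla_YU_{b_i}(x),\qquad\Xi^i=\Xi(\cdot-\xi_i).
\]
The function $\Xi$ is odd, so it has integral zero. By \eqref{KB},
\be
2\|\Xi\|^2=\ell\,\B_{b_i}Y\cdot Y+O(1),\qquad2\int\Xi\cdot\bk\nabla_{Y'}U_{b_i}=\ell\,\B_{b_i}Y'\cdot Y+O(|Y'|).\label{Xi}
\ee
By \eqref{gradA} and $\|\psi\|\le C$,
\be
\chi_i\nabla_YA=iA\,\Xi^i+O_{L^2}(1+X),\qquad\big\|(|A_j|^2-1)\Xi^i_j\big\|\le C.\label{tangent}
\ee
Consequently,
\[
2(\partial_TA,\chi_i\nabla_YA)=2\int\big(\partial_T\hat\vartheta-\bk\nabla_{\dot\xi_i}U_{b_i}(x-\xi_i)\big)\cdot\Xi^i+O\big((1+X)\|\partial_TA\|\big).
\]

Keep $Y$ fixed and put $\mathcal C=2\int\hat\vartheta\cdot\Xi^i$. Since $\int\Xi=0$, estimates \eqref{korn2} and \eqref{Xi} give $|\mathcal C|\le CR\ell^{1/2}$ at all times. Moreover,
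\[
2\int\partial_T\hat\vartheta\cdot\Xi^i=\frac{d\mathcal C}{dT}-2\int\nabla_{\dot\xi_i}\hat\vartheta\cdot\Xi^i.
\]
We split the last integral at $|x-\xi_i|=\ell$. It is bounded by
\[
C|\dot\xi|\big(1+X(\log\ell)^{1/2}+X_0\ell^{1/2}\big).
\]
After multiplication by $R$, all the error terms are $o_1$, by \eqref{bdd}, \eqref{smallterms} and \eqref{speed}. Recalling that $T=R^2\ell\tau$, we obtain from \eqref{force} and \eqref{Xi}
\[
\frac d{d\tau}\Big(\B_{b_i}\frac{\xi_i}R\cdot Y-\frac{\mathcal C}{R\ell}\Big)=-\nabla_{a_i}W(\xi/R)\cdot Y+o_1.
\]
The term $\mathcal C/(R\ell)$ tends to $0$ uniformly. Integrating, comparing with \eqref{law} and applying Gronwall's inequality, we get
\be
\sup_{[0,\tau_1]}|\xi/R-a|\to0.\label{traj}
\ee

\smallskip
\textit{Step 4. The energy stays asymptotically minimal.} Let
\[
Y_i=\B_{b_i}^{-1}\nabla_{a_i}W(\xi/R),\qquad\mathcal P=\sum_i\B_{b_i}Y_i\cdot Y_i.
\]
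The functions $\chi_i$ have disjoint supports. By \eqref{force}, \eqref{Xi}, \eqref{tangent} and \eqref{bdd},
\[
\mathcal P\le2G\Big\|\sum_i\chi_i\nabla_{Y_i}A\Big\|+o_1\le2G\Big(\frac{\ell\mathcal P}2\Big)^{1/2}+CG(1+X)+o_1\le\ell G^2+\frac{\mathcal P}2+o_1.
\]
Thus $d\E/d\tau\le-\mathcal P+o_1$, by \eqref{smallterms}. By \eqref{law} and \eqref{traj}, $\mathcal P$ converges uniformly to $-\frac d{d\tau}W(a(\tau))$. Since the data are well prepared, we obtain, uniformly on $[0,\tau_1]$,
\be
\E(A)\le N(K\ell+\gamma_*)+W(a(\tau))+o(1).\label{upper}
\ee

\smallskip
\textit{Step 5. Conclusion.} Take any sequence of times in $[0,\tau_1]$, and pass to a subsequence along which these times converge. The corresponding fields are bounded in $C^{m+1}$ by \eqref{gain}. By \eqref{traj}, \eqref{upper} and Theorem \ref{expansion}(i), they satisfy \eqref{wp}. This proves \eqref{conv} on $[0,\tau_1]$.

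In particular, Theorem \ref{expansion}(ii) applies at the time $\tau_1$. For large $R$, the conditions on the cores and on $\|A\|_{C^m}$ therefore hold there with a margin. The other two inequalities in \eqref{boot} are strict by \eqref{traj} and \eqref{upper}, because $W(a(\tau))$ is nonincreasing. By continuity and maximality, $\tau_1=\bar\tau$. The bound on $\phi-\bar\phi-\sigma u[A]$ follows from \eqref{gain}. $\square$

\end{document}
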